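\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bfm}{\mathbf{m}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\val}{val}

\begin{document}
\title[Surfaces without negative curves]{Surfaces of arbitrary Picard number without negative curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
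Let $V$ be a rational quadratic space of signature $(1,\rho-1)$. We construct a simply connected smooth complex projective surface whose rational N\'eron--Severi group is isometric to $V$ and on which every curve is ample. In particular, the cone of curves of a surface can be round in every dimension, and no condition on the rational intersection form forces a negative curve to exist. The proof degenerates a fiber product of double planes to a multiple of a blow-up of the plane. It then uses an extension of Nagata's inequality to several groups of points that is uniform in the ratios of their multiplicities.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $X$ be a smooth connected complex projective surface. Curves on $X$ will be reduced and irreducible, and a curve $C$ is negative if $C^2<0$. The Hodge index theorem says that the intersection form on $\NS(X)_\mQ$ has signature $(1,\rho(X)-1)$. The rays in the positive cone therefore form a hyperbolic space, and one obtains the nef cone by removing a half-space for each negative curve. Little is known in general about these half-spaces; the bounded negativity conjecture \cite{AllThem} is one statement about them.

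Chinburg and Stover \cite{CS} used this picture to bound the number of negative curves of genus less than $b_1(X)/4$ by an exponential function of $\rho(X)$. They raised the problem of finding which of the configurations allowed by intersection theory actually come from surfaces. If one wants to prescribe all of the negative curves, then the problem is already difficult for the empty configuration.

\begin{Question}
\label{q:main}
Which rational quadratic spaces occur as $\NS(X)_\mQ$ for a surface $X$ with no negative curves? Is the Picard number of such a surface bounded?
\end{Question}

\noindent In the classical examples the Picard number is bounded. Abelian surfaces have $\rho\le 4$. A K3 surface contains a $(-2)$-curve as soon as $\rho\ge 12$ \cite{Kovacs}, and it contains a curve of self-intersection zero as soon as $\rho\ge 5$. When the canonical class is ample, adjunction and Riemann--Roch no longer determine the negative curves. For the symmetric square of a very general curve, which has $\rho=2$, the problem of finding them was reduced to Nagata's conjecture in \cite{CK} and \cite{Ross}; see \cite{FM} for the Cartesian square. We know of no earlier example of a surface with $\rho>11$ and no negative curves, nor of one with $\rho>4$ on which every curve is ample.

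In this paper we answer Question \ref{q:main} completely.

\begin{thm}
\label{thm:first}
Let $\rho\ge 1$, and let $V$ be a quadratic space over $\mQ$ of signature $(1,\rho-1)$. There is a simply connected smooth complex projective surface $X$ such that $\NS(X)_\mQ$ is isometric to $V$ and every curve on $X$ is ample.
\end{thm}

On such a surface the nef cone and the closed cone of curves both equal the closed positive cone. Any two curves meet, and the complement of any curve is affine. Every nonzero integral class on the boundary of the positive cone has positive degree on all curves and no effective multiple, as in Mumford's example \cite[\S I.10]{Hartshorne}. By Meyer's theorem, there are such classes whenever $\rho\ge 5$.

The surfaces are iterated double covers, and the construction can start from any surface of Picard number one. Write $\langle a_0,\dots,a_n\rangle$ for the diagonal quadratic form with entries $a_i$.

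\begin{thm}
\label{thm:second}
Let $S$ be a smooth complex projective surface with $\rho(S)=1$, and let $\pi:S\to\mP^2$ be a finite morphism. Let $n\ge1$, and let $c_1,\dots,c_n$ be positive integers such that each $k_i=c_i(c_i+1)/2$ is at least $16n\cdot 9^n$. There is a smooth connected Galois cover $X\to S$ with group $(\mZ/2)^n$ such that
\begin{enumerate}
\item $\pi_1(X)\cong\pi_1(S)$;
\item $\NS(X)_\mQ\cong\langle e,-ek_1,\dots,-ek_n\rangle$, where $e=2^n\deg\pi$;
\item every curve on $X$ is ample.
\end{enumerate}
\end{thm}

In terms of the two invariants considered in \cite{CS}, this gives the following.

\begin{cor}
\label{cor:betti}
Let $q\ge0$ and $\rho\ge1$ be integers. There is a smooth complex projective surface with $b_1=2q$ and Picard number $\rho$ on which every curve is ample if and only if $q\ne1$.
\end{cor}

Our surfaces are very general in their families. We do not know whether examples exist over $\overline{\mQ}$, and our results do not decide the bounded negativity conjecture.

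The proof of Theorem \ref{thm:second} depends on the following inequality for plane curves.

\begin{thm}
\label{thm:plane}
Let $n\ge1$ and $k_1,\dots,k_n\ge 16n\cdot 9^n$. Let $Z_1,\dots,Z_n$ be disjoint subsets of $\mP^2$, with $\#Z_i=k_i$, whose union is very general. If a nonzero form of degree $d>0$ has multiplicity at least $m_i\ge0$ at every point of $Z_i$ for each $i$, then
\[
d^2>k_1m_1^2+\dots+k_nm_n^2 .
\]
\end{thm}

For $n=1$ this is a case of Nagata's conjecture, which was proved by OpenAI \cite{OAI1}; see also Tevelev's account \cite{Tevelev}. The analogous statement for equal multiplicities on an arbitrary polarized surface is proved in \cite{OAI2}, once the number of points exceeds a bound that is allowed to depend on the polarization. For our application it is essential that the bound on the $k_i$ be independent of the ratios $m_i/m_j$. A single surface must exclude curves near every point of the sphere at infinity of its hyperbolic space, and on this sphere the ratios are unbounded.

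We use ideas from several sources. The degeneration to the normal cone of a cubic, followed by a degeneration of the cubic that produces a sheared triangle of monomials, is the main idea of \cite{OAI1}. Theorem \ref{thm:shear} is a weighted version of it that can be iterated, and Lemma \ref{lem:straighten} is a form of the row-by-row interpolation in \cite{Tevelev}. Lemma \ref{lem:cut} is Dumnicki's cutting method \cite{Dumnicki}. The relation between double planes and bundles of rank two goes back to Schwarzenberger \cite{Schw}, and the use of a degeneration to transfer Nagata's inequality to another surface appears in \cite{CK} and \cite{Ross}. We include proofs of all the statements about plane curves that we need.

\medskip

The paper is organized as follows. In \S\ref{s:triangles} we give two operations on Newton polygons that preserve the existence of a polynomial with prescribed multiplicities at general points. In \S\ref{s:shear} we show that a right triangle can be replaced by a triangle of the same area with an arbitrary real shear, at the cost of dividing its height by at most $3$. In \S\ref{s:plane} we use this once for each group of points. The shear is chosen so that the group uses up a piece of exactly the right area and what remains is again a triangle. The area of this piece may be arbitrarily small, which accounts for the uniformity in Theorem \ref{thm:plane}.

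In \S\ref{s:double} we construct a fiber product of $n$ double planes whose Picard group has an orthogonal basis $H,v_1,\dots,v_n$. It degenerates to a multiple of the blow-up of $\mP^2$ along $Z_1\cup\dots\cup Z_n$, and $v_i$ specializes to the sum of the exceptional curves over $Z_i$. Theorem \ref{thm:plane} then controls the classes $dH-\sum m_iv_i$ with all $m_i\ge0$. The covering involutions change the signs of the $v_i$ independently, so these classes account for all others. We complete the proofs in \S\ref{s:proofs}.

\section{Triangles and multiplicities}
\label{s:triangles}

\begin{dfn}
Let $\Delta\subset\mR^2$ be a bounded set, and let $\bfm=(m_1,\dots,m_r)$ be a list of positive integers. We say that $\Delta$ \emph{supports} $\bfm$ if for all $p_1,\dots,p_r\in(\mC^*)^2$ there is a nonzero Laurent polynomial with exponents in $\Delta\cap\mZ^2$ that has multiplicity at least $m_l$ at $p_l$ for every $l$.
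\end{dfn}

This says that a certain matrix, whose entries are Laurent polynomials over $\mZ$ in the coordinates of the $p_l$, always has a nonzero kernel. It is therefore enough to check the condition on a Zariski dense set of $r$-tuples, and it then holds over every field of characteristic zero. The condition is preserved by the action of $\mathrm{GL}_2(\mZ)$ on $\Delta$.

We write $m^{\times k}$ for the list consisting of $k$ copies of $m$. For real $a,b>0$, set
\[
T(a,b)=\{(i,j)\in\mR^2\ :\ i,j\ge0,\ \ i/b+j/a\le1\}.
\]
Exchanging the coordinates shows that $T(a,b)$ and $T(b,a)$ support the same lists.

Let $K=\mC((t^\mR))$ be the field of Hahn series. It is algebraically closed and complete for the valuation with $\val(t)=1$, and it has value group $\mR$ and residue field $\mC$. The \emph{reduction} of a nonzero Laurent polynomial over $K$ is obtained by scaling it so that the least valuation of a coefficient is $0$ and passing to the residue field. The same definition applies to a Laurent series whose coefficients tend to zero, and the result is again a nonzero Laurent polynomial over $\mC$. Reduction does not decrease the multiplicity at a point of $(\mC^*)^2$.

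\begin{lemma}
\label{lem:cut}
Let $\lambda$ be a nonzero linear function on $\mR^2$, and let $c\in\mR$. If $\Delta$ supports the concatenation $(\bfm,\bfm')$, then either $\Delta\cap\{\lambda\le c\}$ supports $\bfm$ or $\Delta\cap\{\lambda\ge c\}$ supports $\bfm'$.
\end{lemma}

\begin{proof}
Suppose that both statements fail, and choose points $(x_l,y_l)$ and $(x_l',y_l')$ in $(\mC^*)^2$ at which they respectively fail. Write $\lambda(i,j)=w_1i+w_2j$. There is a nonzero $P=\sum_{\nu\in\Delta}a_\nu x^{\nu_1}y^{\nu_2}$ over $K$ with multiplicities $\bfm$ at the points $(t^{w_1}x_l,t^{w_2}y_l)$ and $\bfm'$ at the points $(x_l',y_l')$. The reduction $Q$ of $P(t^{w_1}x,t^{w_2}y)$ has multiplicities $\bfm$ at the $(x_l,y_l)$, and the reduction $Q'$ of $P$ has multiplicities $\bfm'$ at the $(x_l',y_l')$. By the choice of the points, $Q$ has an exponent $\nu$ with $\lambda(\nu)>c$, and $Q'$ has an exponent $\nu'$ with $\lambda(\nu')<c$. However,
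\[
\val(a_\nu)+\lambda(\nu)\le\val(a_{\nu'})+\lambda(\nu')\quad\text{and}\quad\val(a_{\nu'})\le\val(a_\nu),
\]
so $\lambda(\nu)\le\lambda(\nu')$. This is a contradiction.
\end{proof}

\begin{lemma}
\label{lem:straighten}
Let $\Delta\subset\mR^2$ be a triangle of area $ab/2$ whose projection to one of the coordinate axes has length $a$. If $\Delta$ supports $\bfm$, then so does $T(a,b)$.
\end{lemma}

\begin{proof}
We may assume that the projection to the vertical axis has length $a$. The longest horizontal chord of $\Delta$ then has length $b$. For $0\le i\le b$, the heights at which the horizontal chord has length at least $i$ form an interval of length $a(1-i/b)$.

Let $P(X,U)$ be a nonzero Laurent polynomial over $\mC$ with exponents in $\Delta$, and expand it as a power series in $x=X-1$ and $y=U-1$. Define its first monomial $x^iy^j$ by minimizing $i$ and then $j$. We have $P=(X-1)^iQ$, where $Q(1,U)$ is nonzero and vanishes to order $j$ at $U=1$. If $U^l$ occurs in $Q(1,U)$, then the coefficient of $U^l$ in $P$ is a nonzero multiple of $(X-1)^i$, so the chord at height $l$ has length at least $i$. Thus $i\le b$, and the exponents of $Q(1,U)$ lie in an interval of length $a(1-i/b)$. It follows that $j\le a(1-i/b)$, that is, $(i,j)\in T(a,b)$.

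Choose a basis $P_1,\dots,P_N$ of the Laurent polynomials with exponents in $\Delta$ whose first monomials $x^{i_k}y^{j_k}$ are distinct and have coefficient $1$. Fix an integer $e>a$. Since $j_k<e$, the series
\[
\widetilde P_k=t^{-ei_k-j_k}P_k(1+t^ex,\,1+ty)
\]
lies in $\mC[x,y][[t]]$ and is congruent to $x^{i_k}y^{j_k}$ modulo $t$. Given points $(x_l,y_l)$ of $(\mC^*)^2$, apply the hypothesis over $\mC((t))$ to the points $(1+t^ex_l,1+ty_l)$. We obtain a nontrivial linear combination of the $\widetilde P_k$ with multiplicities $\bfm$ at the $(x_l,y_l)$. Scale its coefficients so that they lie in $\mC[[t]]$ and are not all divisible by $t$. Setting $t=0$ gives a nonzero linear combination of the monomials $x^{i_k}y^{j_k}$ with the required multiplicities.
\end{proof}

These two operations will reduce everything to the following case.

\begin{lemma}
\label{lem:line}
Let $k$ be a positive integer and $\mu>0$. If $T(\mu,k\mu)$ supports $m^{\times k}$, then $m\le\mu$.
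\end{lemma}

\begin{proof}
Give $x$ weight $1$ and $y$ weight $k$. There is a nonzero polynomial $P$ of weighted degree at most $k\mu$ with multiplicity at least $m$ at $k$ distinct points of the line $y=1$. Write $P=(y-1)^eQ$ with $Q(x,1)\ne0$. Then $Q(x,1)$ has degree at most $k(\mu-e)$, and it vanishes to order at least $m-e$ at $k$ points. Hence $k(m-e)\le k(\mu-e)$.
\end{proof}

\section{Shearing a triangle}
\label{s:shear}

The following is the main technical result about polygons.

\begin{thm}
\label{thm:shear}
Suppose that $T(a,b)$ supports $\bfm$. Set
\[
h=\min\{a/2,\ b/3\},\qquad \Lambda=ab/h=\max\{2b,\ 3a\}.
\]
For every $\gamma\in\mR$, some translate of the triangle with vertices $(0,0)$, $(\Lambda,0)$ and $(\gamma,h)$ supports $\bfm$.
\end{thm}

\begin{proof}
It suffices to show that, for every $0<\alpha<1$, the list $\bfm$ is supported by the triangle $\Delta_\alpha$ with vertices
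\[
(-\alpha\Lambda,0),\qquad((1-\alpha)\Lambda,0),\qquad(0,h).
\]
Indeed, since $\Lambda\ge6h$, we can write $\gamma=\alpha\Lambda+\nu h$ with $0<\alpha<1$ and $\nu\in\mZ$. The map $(i,j)\mapsto(i+\nu j,j)$ then carries $\Delta_\alpha$ to a translate of the required triangle.

Let $E$ be the Tate curve over $K$ with parameter $t$, so that $E^{\mathrm{an}}=\mathbb{G}_m^{\mathrm{an}}/t^\mZ$ \cite[\S5.1]{FvdP}. Write $O$ for its origin, and choose a Weierstrass equation $f=y^2-x^3-Ax-B=0$ for $E\smallsetminus\{O\}$.

\medskip
\noindent\emph{Step 1: Expansion in powers of $f$.}
Give $x$ weight $1/b$ and $y$ weight $1/a$. The polynomials with exponents in $T(a,b)$ are those of weighted degree at most $1$, and $f$ has weighted degree $1/h$. Choose one of the monomials $y^2$, $x^3$ that has weight $1/h$, and call a polynomial \emph{normal} if none of its monomials is divisible by the chosen one. A nonzero normal polynomial has nonzero restriction to $E$. Repeated division by $f$ writes a polynomial $P$ of weighted degree at most $1$ as
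\begin{equation}
\label{eq:expand}
P=\sum_{0\le j\le h}f^jP_j,
\end{equation}
where $P_j$ is normal of weighted degree at most $1-j/h$. The monomial $x^iy^l$ has a pole at $O$ of order $2i+3l\le\Lambda(i/b+l/a)$. So $P_j|_E$ has a pole at $O$ of order at most
\[
n_j=\Lambda(1-j/h).
\]

\medskip
\noindent\emph{Step 2: Passage to the normal cone.}
Let $p_l=(x_l,y_l)$ be points of $E(K)\smallsetminus\{O\}$ with $x_ly_l\ne0$, and let $u_l\in K$. We claim that there is a nonzero function
\[
R=\sum_{0\le j\le h}U^jR_j
\]
on $(E\smallsetminus\{O\})\times\mathbb{A}^1$ with multiplicities $\bfm$ at the points $(p_l,u_l)$, where $R_j$ is regular away from $O$ and has a pole of order at most $n_j$ there.

Let $\varepsilon$ be a new variable. Since $y_l\ne0$, there is a series $y_l(\varepsilon)\in K[[\varepsilon]]$ with $y_l(0)=y_l$ and $f(x_l,y_l(\varepsilon))=\varepsilon u_l$. By hypothesis there is a nonzero $P$ over $K((\varepsilon))$, of weighted degree at most $1$, with multiplicities $\bfm$ at the points $(x_l,y_l(\varepsilon))$. The equation $f(x,y)=\varepsilon U$ defines a smooth family of surfaces over $K[[\varepsilon]]$. Its generic fiber is the $(x,y)$-plane, and its special fiber is $(E\smallsetminus\{O\})\times\mathbb{A}^1$. On this family, \eqref{eq:expand} becomes
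\[
P=\sum_jU^j(\varepsilon^jP_j).
\]
Scale $P$ so that the coefficients of all the $\varepsilon^jP_j$ lie in $K[[\varepsilon]]$ and are not all divisible by $\varepsilon$. Let $R$ be the restriction of $P$ to the special fiber. It is nonzero because the $P_j$ are normal. The functions $x-x_l$ and $U-u_l$ are formal coordinates along the section $(x_l,y_l(\varepsilon),u_l)$. The Taylor coefficients of $P$ of order less than $m_l$ in these coordinates vanish, so the same is true for $R$. This proves the claim.

\medskip
\noindent\emph{Step 3: Reduction on a circle.}
Let $X$ be the coordinate on $\mathbb{G}_m$. A nonzero $R_j$ pulls back to a meromorphic function of $X$ that is invariant under $X\mapsto tX$ and has poles only on $t^\mZ$. On the annulus $0<\val(X)<1$ it is a convergent Laurent series $\sum_ic_{ij}X^i$. Its Gauss valuation on the circle $\val(X)=s$ is a continuous function $\phi_j(s)$ of period $1$, and
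\[
\phi_j(s)=\min_i\,(\val(c_{ij})+is)\quad\text{for}\quad0<s<1.
\]
Thus $\phi_j$ is concave and piecewise linear on $[0,1]$. The total decrease of its slope on $(0,1)$ is the number of zeros of $R_j$ in the annulus, which is at most $n_j$.

Suppose that $i$ attains the minimum at $s=\alpha$. Then $i\le\phi_j'\le i+n_j$ on $(0,\alpha)$, and $i-n_j\le\phi_j'\le i$ on $(\alpha,1)$. Integrating these inequalities and using $\phi_j(0)=\phi_j(1)$ gives
\[
-\alpha n_j\le i\le(1-\alpha)n_j .
\]
In other words, $(i,j)\in\Delta_\alpha$.

Now let $(z_l,u_l)$ be general points of $(\mC^*)^2$. Let $p_l\in E(K)$ be the image of $t^\alpha z_l$; it is not a zero of $xy$. Apply Step 2 to the points $(p_l,u_l)$. The reduction of $R(t^\alpha X,U)$ is a nonzero Laurent polynomial with multiplicities $\bfm$ at the points $(z_l,u_l)$, and we have just shown that its exponents lie in $\Delta_\alpha$. So $\Delta_\alpha$ supports $\bfm$.
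\end{proof}

\section{The proof of Theorem \ref{thm:plane}}
\label{s:plane}

We remove the groups of points one at a time.

\begin{lemma}
\label{lem:peel}
Let $0<a\le b$, and let $k_i$ and $m_i$ be positive integers for $1\le i\le n$. Suppose that there are real numbers $0<\mu_i<m_i$ such that
\begin{equation}
\label{eq:peel}
\sum_{i=1}^nk_i\mu_i^2=ab,\qquad a^2\le k_n\mu_n^2,\qquad\mu_i\le3^{-n}a\ \text{ for all } i.
\end{equation}
Then $T(a,b)$ does not support $\bfm=(m_1^{\times k_1},\dots,m_n^{\times k_n})$.
\end{lemma}

\begin{proof}
We use induction on $n$. Suppose that $T(a,b)$ supports $\bfm$, and let $h$ and $\Lambda$ be as in Theorem \ref{thm:shear}. Since $a\le b$, we have $a/3\le h\le a/2$. In particular $\mu_1\le h$. Set
\[
\gamma=k_1\mu_1,\qquad\Lambda_1=k_1\mu_1^2/h,
\]
so that $\Lambda_1\le\gamma$ and $\Lambda_1\le\Lambda$. Theorem \ref{thm:shear} gives a triangle $\Delta$ that supports $\bfm$ and has vertices $(0,0)$, $(\Lambda,0)$, $(\gamma,h)$ up to translation. Lemmas \ref{lem:cut} and \ref{lem:straighten} apply to triangles in any position, so we omit the translation from the notation.

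Let $\Delta_1\subseteq\Delta$ be the triangle with vertices $(0,0)$, $(\Lambda_1,0)$, $(\gamma,h)$. Its area is $k_1\mu_1^2/2$, and its projection to the horizontal axis has length $k_1\mu_1$. If $\Delta_1$ supported $m_1^{\times k_1}$, then so would $T(\mu_1,k_1\mu_1)$, by Lemma \ref{lem:straighten}. Since $\mu_1<m_1$, this would contradict Lemma \ref{lem:line}. When $n=1$ we have $\Delta_1=\Delta$, and the proof is complete.

Suppose that $n>1$, and apply Lemma \ref{lem:cut} to the line through $(\Lambda_1,0)$ and $(\gamma,h)$. It shows that the triangle with vertices $(\Lambda_1,0)$, $(\Lambda,0)$, $(\gamma,h)$ supports $(m_2^{\times k_2},\dots,m_n^{\times k_n})$. The projection of this triangle to the vertical axis has length $h$. By Lemma \ref{lem:straighten}, the same list is supported by $T(h,b')$, where $b'=\Lambda-\Lambda_1$. We have
\[
hb'=\sum_{i=2}^nk_i\mu_i^2,\qquad h^2\le a^2\le k_n\mu_n^2,\qquad\mu_i\le3^{-n}a\le3^{-(n-1)}h.
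\]
The first two of these imply $h\le b'$. This contradicts the lemma for $n-1$ groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
We may assume that the $m_i$ are integers. The theorem is clear if they all vanish, and otherwise we may discard the groups with $m_i=0$. There are countably many choices of $d$ and the $m_i$. So it suffices to show that $T(d,d)$ does not support $\bfm=(m_1^{\times k_1},\dots,m_n^{\times k_n})$ when $d^2\le\sum k_im_i^2$. Suppose that it does, and number the groups so that $k_nm_n^2$ is the largest of the $k_im_i^2$.

Choose a transcendental number $\gamma$ with $3\sqrt n\,d\le\gamma\le4\sqrt n\,d$, and apply Theorem \ref{thm:shear} with $h=d/3$ and $\Lambda=3d\le\gamma$. The resulting triangle has area $d^2/2$, and its horizontal projection has length $\gamma$. By Lemma \ref{lem:straighten}, $T(d^2/\gamma,\gamma)$ supports $\bfm$. A lattice point $(i,j)$ on its hypotenuse would satisfy $j\gamma^2-d^2\gamma+id^2=0$, so there is none. Hence, for some $0<\eta<1$, the smaller triangle $T(a,b)$ with
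\[
a=\eta d^2/\gamma,\qquad b=\eta\gamma
\]
contains the same lattice points and also supports $\bfm$.

We have $ab<d^2\le\sum k_im_i^2$. Let $\mu_i=\theta m_i$, where $0<\theta<1$ is chosen so that $\sum k_i\mu_i^2=ab$. The choice of $\gamma$ gives
\[
\frac{ab}{16n}\le a^2\le\frac{ab}{9n}.
\]
Therefore $a\le b$ and $a^2\le ab/n\le k_n\mu_n^2$. Moreover,
\[
\mu_i^2\le\frac{ab}{k_i}\le\frac{16n\,a^2}{k_i}\le9^{-n}a^2 .
\]
Thus \eqref{eq:peel} holds, and Lemma \ref{lem:peel} gives a contradiction.
\end{proof}

\section{Fiber products of double planes}
\label{s:double}

Fix $n$, $c_i$ and $k_i=c_i(c_i+1)/2$ as in Theorem \ref{thm:second}. In particular $c_i\ge4$. Write a point of
\[
\mP^2\times\mP^{c_1+1}\times\dots\times\mP^{c_n+1}
\]
as $(p,y_1,\dots,y_n)$, where $y_i=(y_{i,0},\dots,y_{i,c_i+1})$ is a row vector. Let $H,\xi_1,\dots,\xi_n$ be the hyperplane classes of the factors, and set
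\[
v_i=c_iH-\xi_i .
\]
We use the same symbols for the pullbacks of these line bundles.

Let $\mathcal{A}$ be the affine space of tuples $\tau=(M_1,\dots,M_n,q_1,\dots,q_n)$, where $M_i$ is a $(c_i+2)\times c_i$ matrix of linear forms on $\mP^2$ and $q_i$ is a quadratic form on $\mP^{c_i+1}$. Define $X_\tau$ by the equations
\begin{equation}
\label{eq:ci}
y_iM_i(p)=0,\qquad q_i(y_i)=0\qquad(1\le i\le n).
\end{equation}
There are $\sum(c_i+1)$ equations. Over the open subset of $\mathcal{A}$ where $\dim X_\tau=2$, the $X_\tau$ therefore form a flat family of complete intersections.

\begin{lemma}
\label{lem:vanish}
Let $d>0$ and $m_1,\dots,m_n\ge0$ be integers with $d^2\le\sum k_im_i^2$, and let $L=dH-\sum m_iv_i$. Then $H^0(X_\tau,L)=0$ for all $\tau$ in a nonempty Zariski open subset of $\mathcal{A}$.
\end{lemma}

\begin{proof}
By semicontinuity it is enough to find one such $\tau$ with $\dim X_\tau=2$. Choose $Z_1,\dots,Z_n$ as in Theorem \ref{thm:plane}. The $c_i(c_i+1)/2$ general points of $Z_i$ lie on no curve of degree $c_i-1$, and they impose independent conditions in that degree. Their ideal therefore has a linear Hilbert--Burch resolution \cite[Ch.\ 3]{Eisenbud}
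\[
0\longrightarrow\cO(-1)^{c_i}\overset{M_i'}{\longrightarrow}\cO^{c_i+1}\longrightarrow\mathcal{I}_{Z_i}(c_i)\longrightarrow0 .
\]
Write $y_i'=(y_{i,1},\dots,y_{i,c_i+1})$. The equations $y_i'M_i'(p)=0$ define the subscheme $\Proj\Sym(\mathcal{I}_{Z_i}(c_i))$ of $\mP^2\times\mP^{c_i}$. This is the blow-up of $Z_i$, because $Z_i$ is a local complete intersection. On it we have $\xi_i=c_iH-F_i$, where $F_i$ is the sum of the exceptional curves over $Z_i$. The $Z_i$ are disjoint, so the fiber product $Y$ of these surfaces over $\mP^2$ is the blow-up of $\bigcup Z_i$. On $Y$ we have $L=dH-\sum m_iF_i$, and Theorem \ref{thm:plane} says that $H^0(Y,L)=0$.

Let $M_i$ be obtained by placing a row of zeros above $M_i'$, and let $q_i=y_{i,0}^2$. For this $\tau$, forgetting the coordinates $y_{i,0}$ defines a finite morphism $g:X_\tau\to Y$. It is compatible with $H$ and the $\xi_i$, and
\[
g_*\cO_{X_\tau}=\bigoplus_{I\subseteq\{1,\dots,n\}}\cO_Y\Bigl(-\sum_{i\in I}\xi_i\Bigr).
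\]
Each $\xi_i$ is effective on the integral surface $Y$, so every summand of $H^0(X_\tau,L)$ injects into $H^0(Y,L)=0$.
\end{proof}

To compute the Picard group of $X_\tau$ we use the following Noether--Lefschetz theorem of Ravindra and Srinivas \cite[Thm.\ 1]{RS}. We state it only for smooth threefolds.

\begin{thm}
\label{thm:RS}
Let $W$ be a smooth complex projective threefold, and let $f:W\to\mP^N$ be a finite morphism. Suppose that $(f_*\omega_W)(1)$ is globally generated. If $D$ is the inverse image of a very general hyperplane, then the restriction map $\Pic(W)\to\Pic(D)$ is an isomorphism.
\end{thm}

\begin{lemma}
\label{lem:picard}
Let $S$ be a smooth connected projective surface with a finite morphism $\pi:S\to\mP^2$. Let $\Omega\subseteq\mathcal{A}$ be the complement of countably many proper Zariski closed subsets. There is a $\tau\in\Omega$ with the following properties.
\begin{enumerate}
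\item[(i)] $X_\tau$ is the fiber product over $\mP^2$ of $n$ smooth double planes. The $i$th covering involution $\iota_i$ sends $v_i$ to $-v_i$, and it fixes $H$ and the other $v_j$.
\item[(ii)] The classes $H,v_1,\dots,v_n$ are orthogonal on $X_\tau$, with $H^2=2^n$ and $v_i^2=-2^nk_i$.
\item[(iii)] For $B=\mP^2$ and for $B=S$, the surface $B\times_{\mP^2}X_\tau$ is smooth and connected. Its fundamental group is $\pi_1(B)$, and its Picard group is
\[
\Pic(B)\oplus\mZ v_1\oplus\dots\oplus\mZ v_n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First consider one factor, and omit the index $i$. The $(c+2)\times c$ matrices of rank less than $c$ have codimension $3$. So for general $M$ there is an exact sequence of vector bundles on $\mP^2$
\[
0\longrightarrow\cO(-1)^c\overset{M}{\longrightarrow}\cO^{c+2}\longrightarrow\cE\longrightarrow0,
\]
where $\cE$ has rank $2$. The equations $yM(p)=0$ define the $\mP^1$-bundle $\mP(\cE)$ of rank one quotients of $\cE$. Its tautological class is $\xi$, and its relative canonical class is $cH-2\xi$.

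The fiber of $\mP(\cE)\to\mP^{c+1}$ over $y$ is the projectivized kernel of a $c\times3$ matrix whose entries are general linear forms in $y$. The $c\times3$ matrices of rank at most $1$ have codimension $2(c-1)\ge c+2$. Every nonempty fiber is therefore a reduced point, and $\mP(\cE)\to\mP^{c+1}$ is a closed immersion.

A general quadratic form $q$ cuts out a smooth surface $Q\subset\mP(\cE)$. The corresponding section of the globally generated rank $3$ bundle $\Sym^2\cE$ vanishes nowhere, so $Q\to\mP^2$ is finite of degree $2$. The class of $Q$ in $\mP^2\times\mP^{c+1}$ is $2\xi(H+\xi)^c$. Hence on $Q$ we have
\[
H^2=2,\qquad H\cdot\xi=2c,\qquad\xi^2=c(c-1),
\]
and so $H\cdot v=0$ and $v^2=-c(c+1)=-2k$. If $\iota$ is the covering involution, then $v+\iota^*v$ is the pullback of a line bundle of degree $0$ on $\mP^2$. Thus $\iota^*v=-v$. This proves (i). Once we know that $X_\tau$ is smooth, (ii) follows: the self-intersections are computed by pullback from the factors, and $v_i\cdot v_j=0$ for $i\ne j$ because $\iota_i$ changes the sign of this number.

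Choose very general $M_1,\dots,M_n$, and then choose very general $q_1,\dots,q_n$ in succession. At each stage we can require that the slice of $\mathcal{A}$ determined by our choices lie in none of the closed sets removed from $\Omega$. This ensures that $\tau\in\Omega$. To prove (iii), set
\[
B_0=B,\qquad W_i=B_{i-1}\times_{\mP^2}\mP(\cE_i),\qquad B_i=B_{i-1}\times_{\mP^2}Q_i\subset W_i .
\]
Suppose inductively that $B_{i-1}$ is smooth and connected, and let $\varphi:B_{i-1}\to\mP^2$ be its finite structure map. Then $W_i$ is a $\mP^1$-bundle over $B_{i-1}$, so it has the same fundamental group, and $\Pic(W_i)=\Pic(B_{i-1})\oplus\mZ v_i$.

Let $\psi:W_i\to\mP(\cE_i)$ be the projection, and let $f$ be its composition with the embedding of $\mP(\cE_i)$ by the quadrics of $\mP^{c_i+1}$. Then $f$ is finite, and $B_i$ is the inverse image of a very general hyperplane. By the theorems of Bertini and Lefschetz, $B_i$ is smooth and connected with $\pi_1(B_i)=\pi_1(W_i)$. By flat base change, $\psi_*\omega_{W_i}\otimes\cO(2\xi_i)$ is the pullback to $\mP(\cE_i)$ of $(\varphi_*\omega_{B_{i-1}})(c_i)$. Kodaira vanishing shows that $(\varphi_*\omega_{B_{i-1}})(3)$ is $0$-regular, and hence globally generated. Therefore $(f_*\omega_{W_i})(1)$ is globally generated, and Theorem \ref{thm:RS} gives $\Pic(B_i)=\Pic(W_i)$. A very general $q_i$ works for both choices of $B$, which proves (iii).
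\end{proof}

\section{The proofs of Theorems \ref{thm:second} and \ref{thm:first}}
\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:second}]
Let $\Omega$ be the intersection of the countably many open sets provided by Lemma \ref{lem:vanish}, and choose $\tau\in\Omega$ as in Lemma \ref{lem:picard}. Then $X=S\times_{\mP^2}X_\tau$ is a smooth connected $(\mZ/2)^n$-cover of $S$ that satisfies (1) and (2).

Let $D$ be a nonzero effective divisor on $X_\tau$. By Lemma \ref{lem:picard}(iii), it is linearly equivalent to $dH-\sum m_iv_i$ for some integers $d$ and $m_i$. We have $d>0$ because $H$ is ample. Applying $\iota_i$ for each $i$ with $m_i<0$ produces a nonzero section of $dH-\sum|m_i|v_i$. Since $\tau\in\Omega$, it follows that $d^2>\sum k_im_i^2$. Thus
\[
D^2=2^n\Bigl(d^2-\sum k_im_i^2\Bigr)>0 .
\]

Now let $C$ be a curve on $X$. The projection $g:X\to X_\tau$ is finite, and both surfaces have Picard number $n+1$. So $C$ is numerically equivalent to $g^*\delta$ for some $\delta\in\NS(X_\tau)_\mQ$. The nonzero effective divisor $g_*C$ has class $(\deg g)\delta$. Therefore $\delta^2>0$, and hence $C^2>0$. All curves on $X$ thus lie in the open positive cone, and by the Hodge index theorem any two of them have positive intersection number. The Nakai--Moishezon criterion now shows that $C$ is ample.
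\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Let $n=\rho-1$, and write $V\cong\langle e,-ed_1,\dots,-ed_n\rangle$ with $e$ and the $d_i$ positive integers. Let $S\subset\mP^3$ be a very general surface of degree $2^{n+2}e$. It is simply connected, and $\rho(S)=1$ by the classical Noether--Lefschetz theorem. If $n=0$, take $X=S$. Otherwise, let $\pi:S\to\mP^2$ be projection from a point not on $S$. Then $2^n\deg\pi$ is $e$ times a square.

Suppose first that no $2d_i$ is a square. The Pell equation $x^2-8d_iy^2=1$ then has arbitrarily large positive solutions, and in each of them $x$ is odd. Writing $x=2c_i+1$ gives
\[
k_i=\frac{c_i(c_i+1)}{2}=\frac{x^2-1}{8}=d_iy^2 .
\]
We can therefore choose $k_i\ge16n\cdot9^n$ in the square class of $d_i$, and Theorem \ref{thm:second} provides the required surface.

If $n\ge2$, we can always reduce to this case. Suppose, for example, that $2d_1$ is a square. The positive definite binary form $\langle2,d_2\rangle$ represents infinitely many square classes, since a primitive positive binary form represents infinitely many primes. So it represents an integer $r$ that is in neither the square class of $2$ nor that of $d_2$. Then $\langle d_1,d_2\rangle\cong\langle r,2d_2r\rangle$, and neither new entry is in the square class of $2$. Repeating this removes all entries in that class.

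It remains to treat $V\cong\langle e,-2e\rangle$. Every even lattice of signature $(1,1)$ is the Picard lattice of a projective K3 surface \cite[Cor.\ 2.9]{Morrison}. Let $X$ be one with Picard lattice $\langle4e,-8e\rangle$. Then $X$ is simply connected and $\NS(X)_\mQ\cong V$. This lattice represents neither $-2$ nor, nontrivially, $0$. By adjunction every curve on $X$ has positive self-intersection, and as before it follows that every curve is ample.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
If $q=1$, then the Albanese map is a fibration over an elliptic curve, and a component of a fiber is not ample. If $q\ne1$, there is a surface $S$ with $b_1(S)=2q$ and $\rho(S)=1$. For $q=0$ take $\mP^2$, and for $q=2$ take a very general principally polarized abelian surface. For $q\ge3$, take a very general complete intersection of sufficiently ample divisors in an abelian variety of dimension $q$ and Picard number one, and apply the Lefschetz theorem and Theorem \ref{thm:RS}. Every curve on $S$ is ample, which settles the case $\rho=1$. For $\rho>1$, apply Theorem \ref{thm:second} to any finite morphism $S\to\mP^2$, with $n=\rho-1$.
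\end{proof}

\end{document}
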